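# Smooth Real Algebraic Hypersurfaces Can Be Triangulated in Singly Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a subdivision algorithm that triangulates a smooth real algebraic hypersurface, and more generally a transversal arrangement of hypersurfaces in a cube, in worst-case singly exponential time. For $q$ integer polynomials in $n$ variables, of degree at most $d$ and bit-size at most $\tau$, it performs $(qd\tau)^{n^{O(1)}}$ bit operations. For real coefficients, the triangulation has $(qd\log\kappa)^{n^{O(1)}}$ simplices, where $\kappa$ is a condition number. The previous bounds were doubly exponential in $n$ or polynomial in $\kappa$. Boxes are replaced by curved cells, which come from a normal form for the Taylor series of the input, and the cells are counted by continuous amortization.

## 1 Introduction

A triangulation records the whole topology of a real algebraic set and of its position in space. The classical way to compute one is cylindrical algebraic decomposition, whose cost $(qd)^{2^{O(n)}}$ is doubly exponential in the number of variables [3, 20]. Many questions about such sets have singly exponential algorithms, but triangulation has resisted; see the survey [1]. Kerber and Sagraloff [17] asked how many simplices a complex isotopic to a hypersurface needs, and settled the case of plane curves. To our knowledge, no singly exponential upper bound was available even for smooth compact hypersurfaces.

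For smooth input, the practical alternative is subdivision, as in the algorithm of Plantinga and Vegter [19]. Burr, Gao and Tsigaridas [9] bounded the number of its boxes by a quantity exponential in $d$ and $\tau$, and doubly exponential in $n$. Cucker, Ergür and Tonelli-Cueto [13] bounded it by the integral of the $n$th power of a local condition number. They deduced average and smoothed bounds that are polynomial in $d$ for fixed $n$. Grid methods for homology [8] have a cost polynomial in the condition number too, and Whitney's method [7] has a cost polynomial in the inverse of the reach.

These methods share an obstacle. The condition number of an integer input can be as large as $2^{\tau d^{\Omega(n)}}$, and a set can be thin along a whole curved subvariety. Boxes then have to be tiny along all of that subvariety.

In this paper we replace the condition number by its logarithm, while keeping a singly exponential dependence on $n$ (Theorem 3.1). This gives a deterministic algorithm that triangulates every regular integer input in singly exponential time (Theorem 3.2). No randomness assumption is made. Three remarks put the result in context.

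**(1)** We attach to every point $p$ a holomorphic chart $\phi_p$ in which the input, suitably scaled, varies little. The chart is obtained by rescaling and shearing one variable at a time. Two facts drive the proof. The charts of nearby points differ by a map close to a translation, so they define a Riemannian metric that is almost flat at a controlled scale. Moreover, a finite jet of the input in the chart moves at a definite speed when $p$ moves in any direction. The area formula then bounds the volume of the metric by an algebraic degree.

**(2)** Several ingredients have precedents. Counting cells by an integral is the continuous amortization of Burr, Krahmer and Yap [10]. Using derivatives to reparametrize one variable at a time goes back to the Yomdin–Gromov lemma [15]. Coverings by logarithmically many analytic charts appear in [22, 12], and complex cells [4] give bounds polynomial in the degree for fixed $n$. These works do not provide the singly exponential dependence on $n$ or the control of transition maps that we need. Geometries built from pointwise scales are familiar from [14, 18]. Lemma 5.2 is a variant of Yomdin's quantitative Sard theorem [21], and the weighted Voronoi cells of Section 6 follow ideas of [11, 6].

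**(3)** We do not treat singular sets. The output is an abstract simplicial complex that triangulates the cube together with the hypersurfaces. It is not a linear mesh at a prescribed Hausdorff distance $\delta$, which already for a circle needs about $\delta^{-1/2}$ segments. We have not optimized the exponent, and we make no claim of practical efficiency.

## Outline

Section 2 describes the algorithm and Section 3 states the main results. Section 4 constructs the charts and the metric. Section 5 bounds volumes in this metric. Section 6 proves that the algorithm is correct and bounds the size of its output. Section 7 deals with finite precision and bit cost.

## Notation

We assume $n,d\ge2$ and put $N=\binom{n+d}{n}$. We write $|\cdot|$ for the Euclidean norm, $\square_r=[-r,r]^n$, and $\Delta_\rho$ for the open complex polydisc of radius $\rho$. We abbreviate $t_{>j}=(t_{j+1},\dots,t_n)$, and similarly $t_{<j}$ and $t_{\le j}$. The logarithm $\log$ is in base 2.

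Let $L$ be the integer fixed in §2.1. A quantity is **moderate** if it is at most $(qdL)^{n^C}$ for an absolute constant $C$. A product of $n^{O(1)}$ factors with a common moderate bound is moderate.

A semialgebraic set has **moderate complexity** if it is defined by a first-order formula with $O(n)$ variables, a bounded number of quantifier blocks, and moderately many real polynomials of moderate degree. Such a set has a moderate number of connected components. This follows from effective quantifier elimination and the bound on the components of sign conditions [2, 3]. Sentences of this kind, with moderate length and rational coefficients of moderate bit-size, are decided in moderate time [2].

## 2 The Curved Subdivision Algorithm

### 2.1 Input, output and condition number

A *system* is a tuple $f=(f_1,\dots,f_q)$ of real polynomials of degree at most $d$ in $n$ variables. Its first $2n$ entries are the polynomials $1\pm X_k$ that define the cube $\square_1$.

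The system is *regular* if, at each point of $\square_1$, the gradients of the $f_i$ that vanish there are linearly independent. For $q=2n+1$, this says that the hypersurface $f_q=0$ is nonsingular in the cube and transversal to its faces. Every compact hypersurface on which the gradient does not vanish gives a regular system after rescaling.

**Definition 2.1.** A *triangulation* of $f$ is a finite simplicial complex $\mathcal K$, with a sign vector attached to each simplex, that has the following property. There is a homeomorphism $|\mathcal K|\to\square_1$ such that, on the image of each open simplex, $f$ has the attached signs.

Thus $\mathcal K$ triangulates at once the cube, each hypersurface, and each subset of the cube defined by sign conditions on $f$.

**Definition 2.2.** A family of functions $(u_i)$ is *$\gamma$-transversal* on a subset $X$ of a Riemannian manifold if the following holds. For every $x\in X$, every nonempty set $S$ of indices with $|u_i(x)|\le\gamma$ for $i\in S$, and every unit vector $\mu\in\mathbb R^S$,
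$$\Big|\sum_{i\in S}\mu_i\nabla u_i(x)\Big|>\gamma .$$

It suffices to check the sets with $|S|\le n+1$.

We scale each $f_i$ so that the absolute values of its coefficients add up to 1. The *condition number* $\kappa(f)$ is the infimum of $1/\gamma$ over all $\gamma$ for which $f$ is $\gamma$-transversal on $\square_1$. It is at least 2, and it is finite exactly when $f$ is regular. We fix an integer $L$ with $\kappa(f)<2^L$ and put $\varepsilon=2^{-L}$.

### 2.2 Abstract level: Algorithm Curved-Subdivision

The algorithm uses the metric $g$ of §4.4 and a scale $h$ with $1/h$ moderate. The terms in it are defined in Section 6.

> **Algorithm Curved-Subdivision**
>
> **Input:** a system $f$ and an integer $L$. **Precondition:** $\kappa(f)<2^L$.
>
> 1. Choose a net of sites at scale $h$ for the metric $g$.
> 2. Choose levels $c_i\in[0,1)$ so that the walls $f_i=\varepsilon c_i$ are transversal for $g$.
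> 3. Choose weights for the sites so that their Voronoi cells and the walls are in general position.
> 4. In the chart of each inner site, replace bisectors and walls by affine models, and list the resulting cells.
>
> **Output:** the complex of chains of these cells. **Postcondition:** it is a triangulation of $f$.

## 3 Main results

All implied constants are absolute.

**Theorem 3.1 (Size).** *Every regular system $f$ has a triangulation with at most*
$$\big(qd\log\kappa(f)\big)^{n^{O(1)}}$$
*simplices.*

**Theorem 3.2 (Bit cost).** *There is a deterministic algorithm that, given a regular system with integer coefficients of bit-size at most $\tau$, computes a triangulation of it with*
$$(qd\tau)^{n^{O(1)}}$$
*bit operations.*

The last result does not involve the condition number or the size of the coefficients.

**Corollary 3.3.** *Every regular system with real coefficients has a triangulation with at most $d^{\,qNn^{O(1)}}$ simplices. In particular, for fixed $d$, every compact nonsingular hypersurface of degree $d$ in $\mathbb R^n$ can be triangulated with $2^{n^{O(1)}}$ simplices, where the exponent now depends on $d$.*

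## 4 Geometric framework

### 4.1 Weighted norms

Put
$$\theta=2^{-n-1},\quad a_k=(40n)^ka,\quad b=40n\,a_n,\quad B=16b(b+1)^n/\theta,\quad \eta_j=B^{-j},\quad K=B^{5n^2}.$$
Here $a$ is the least integer with $a\ge L+2d+q$ and $2^a\ge B^n$. Then $a=O(L+d+q+n^4)$, so $b$, $B$, $1/\eta_n$ and $K$ are moderate.

Give the monomial $t^\alpha$ the weight
$$\omega(\alpha)=\prod_{k=1}^n\theta^{\max\{0,\ \alpha_k-a_k\}}.$$
For a formal series $u=\sum u_\alpha t^\alpha$ with scalar or vector coefficients, let $\bar u$ be its truncation to $\alpha\in[0,b]^n$. Define
$$\|u\|=\sum_\alpha\omega(\alpha)|u_\alpha|,\qquad \langle u,v\rangle=\sum_{\alpha\in[0,b]^n}\omega(\alpha)^2\,u_\alpha\cdot v_\alpha,\qquad \|u\|_2=\langle u,u\rangle^{1/2}.$$

The weight is nonincreasing and submultiplicative, and $\omega(\alpha)\ge\theta^{|\alpha|}$. This gives the following facts.

- $\|uv\|\le\|u\|\|v\|$ and $\|\overline{uv}\|\le\|\bar u\|\|\bar v\|$.
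- $|u|\le\|u\|$ on $\Delta_\theta$.
- $\|u\|_2\le\|\bar u\|\le(b+1)^{n/2}\|u\|_2$.
- On truncated series, $\partial_j$ has norm at most $b/\theta$ for both norms.

If $V=\bar V$ involves only $t_{\le j}$, let $\langle V,u\rangle_j$ be the series in $t_{>j}$ obtained by pairing $V$ with the coefficient in $u$ of each monomial in $t_{>j}$. This operation is linear over series in $t_{>j}$ and commutes with $\partial_k$ for $k>j$. It satisfies $\|\langle V,u\rangle_j\|\le\|V\|_2\|u\|$.

### 4.2 Adapted charts

Fix $p\in\square_3$ and $\sigma\in[0,1/\varepsilon]^q$, and let
$$G(x)=\big(\sigma_1(f_1(x)-f_1(p)),\dots,\sigma_q(f_q(x)-f_q(p)),\ x-p\big).$$
Note that $|G(x)|\le2^a$ for all complex $x$ with $|x-p|_\infty\le1$.

A *triangular map* at $p$ is a formal map $x=\phi(t)$ of the form
$$x_j=p_j+r_jt_j+A_j(t_{>j}),\qquad r_j>0,\quad A_j(0)=0 .$$
Put $H=G\circ\phi$. Let $H_j$ be the sum of the terms of $H$ that involve $t_j$ and no later variable. Set
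$$V_j=\partial_j\bar H_j,\qquad \ell_j(u)=\langle V_j,u\rangle_j\,/\,\|V_j\|_2^2 .$$

**Definition 4.1.** The map $\phi$ is *adapted* if, for every $j$,
$$(\mathrm N_j)\quad \|H_j\|_2=\eta_j,\qquad\qquad (\mathrm G_j)\quad \ell_j(H)\text{ is a constant series.}$$

Condition $(\mathrm N_j)$ fixes the scale of $t_j$. Condition $(\mathrm G_j)$ shears $t_j$ so that the later variables do not move $H$ in the direction $V_j$. Near the parabola $X_1=X_2^2$, for instance, the chart is thin across the parabola and bends along it.

Suppose $\phi$ is adapted. Then $\|V_j\|_2\ge\|H_j\|_2=\eta_j$. Also, $\|\bar H_k\|$ and $\|\partial_j\bar H_k\|$ are at most $\eta_{k-1}/16$, where $\eta_0=1$. Since $\ell_j(\partial_j\bar H_j)=1$ and $\partial_j\bar H_k=0$ for $k<j$, we get
$$\|\ell_j(u)\|\le\|u\|/\eta_j,\qquad \|\bar H\|,\ \|\partial_j\bar H\|\le\tfrac18,\qquad \|\ell_j(\partial_j\bar H)-1\|\le\tfrac18. \tag{4.1}$$
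As $V_j$ has degree less than $b$ in $t_j$, the truncation of $\ell_j(\partial_jH)$ is $\ell_j(\partial_j\bar H)$. Its constant term is 1.

**Proposition 4.2.** *For each $(p,\sigma)$ there is an adapted map, whose coefficients depend smoothly on $(p,\sigma)$. Let $z_j=\|V_j\|_2^{-2}$, and let $T\ge nb$ be moderate. The coefficients of order at most $T$ of $\phi$ and of the $f_i\circ\phi$ are polynomials of moderate degree in $p$, the $\sigma_i^2$, the $r_j$ and the $z_j$. The conditions $r_j>0$, $(\mathrm N_j)$ and $z_j\|V_j\|_2^2=1$ determine the $r_j$ and $z_j$.*

*Proof.* Start from $G(p+y)$. At stage $j$ we have a series $\hat H(t_{<j},y_j,y_{>j})$, and we substitute $y_j=r_j(t_j+\beta(y_{>j}))$ with $\beta(0)=0$.

The series $H_j$ is read from $\hat H(t_{<j},r_jt_j,0)$. So $\|H_j\|_2^2$ is a polynomial in $r_j^2$ with nonnegative coefficients and no constant term. Its linear coefficient is positive, because $y_j$ is a component of $\hat H$. Hence $(\mathrm N_j)$ has a unique positive root, which is simple. This fixes $r_j$, $V_j$ and $z_j$.

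Condition $(\mathrm G_j)$ asks that
$$z_j\big\langle V_j,\ \hat H(t_{<j},r_j(t_j+\beta),y_{>j})\big\rangle_j$$
be equal to its value at $\beta=0$, $y_{>j}=0$. The coefficient of $\beta$ in this series is 1, so the formal implicit function theorem gives a unique solution $\beta(y_{>j})$. Later substitutions only involve $y_{>j}$, so they preserve $(\mathrm N_j)$ and $(\mathrm G_j)$.

The coefficients of $\beta$ up to order $T'$ are polynomials of degree at most $2T'$ in those of its equation. These involve $\hat H$ up to order $T'+nb$. So it is enough to start at order $T+n^2b$, and each of the $n$ stages multiplies degrees by $(T+n^2b)^{O(1)}$. The $\sigma_i$ enter the equations only through inner products, hence only through their squares. ∎

The weights are designed so that the truncation loses almost nothing. This is the content of the next result.

**Proposition 4.3.** *The adapted map converges on $\Delta_{4\theta}$, and $|\phi-p|_\infty\le1$ there. Moreover,*
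$$\|H\|,\ \|\partial_jH\|\le\tfrac14,\qquad \|\ell_j(\partial_jH)-1\|\le\tfrac14. \tag{4.2}$$

*Proof.* Let $\rho_i=2^{1-i}$, and let $\mathfrak a_i$ be the ideal generated by the $t_k^{a_k+1}$ with $k>i$. Let $\psi^1$ be the truncation of $\phi$ to the exponents with $\alpha_k\le a_k$ for all $k$. We construct triangular maps $\psi^i$ at $p$, with the same $r_k$ as $\phi$, such that:

1. $\psi^i$ is holomorphic on $\Delta_{\rho_i}$ and $|\psi^i-p|_\infty\le1$;
2. $\ell_k(G\circ\psi^i)=\ell_k(H)$ for $k<i$, where $\ell_k$ is the functional of $\phi$;
3. the components of $\psi^i$ of index at least $i$ are those of $\psi^1$;
4. $\psi^i\equiv\phi$ modulo $\mathfrak a_i$.

Since $\mathfrak a_n=0$ and $\rho_n=4\theta$, the case $i=n$ gives the first claim.

For $i=1$, property 1 follows from (4.1), because the retained monomials have weight 1. Property 4 holds because $\phi$ is affine in $t_1$.

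*The correction.* Given $\psi^i$ with $i<n$, write $t'=t_{>i}$ and
$$\Phi(\beta,t')=\ell_i\big((G\circ\psi^i)(t_{<i},t_i+\beta,t')\big)-\ell_i(H).$$
This function is holomorphic for $|\beta|<\rho_i/2$ and $|t'|_\infty<\rho_i$. Apply Cauchy's estimate in $t_{\le i}$ with radius $\rho_i/2\ge2\theta$. As $\omega(\alpha)\le\theta^{|\alpha|-2a_i}$ for $\alpha\in\mathbb N^i$, we get
$$|\Phi|\le 2\eta_i^{-1}2^{a+n}\theta^{-2a_i}\le W:=2^{4na_i}.$$

Consider a function bounded by $W^2$ for $|t'|_\infty<\rho_i$. For $|t'|_\infty<\rho_i/2$, the part of its Taylor series that lies in $\mathfrak a_i$ is at most
$$n2^n2^{-a_{i+1}}W^2\le W^{-7}.$$
This applies to $\Phi(0,\cdot)$ and to $\partial_\beta\Phi(0,\cdot)$.

By property 4 and $(\mathrm G_i)$, all of $\Phi(0,\cdot)$ lies in $\mathfrak a_i$. By property 4 and (4.1), the part of $\partial_\beta\Phi(0,\cdot)$ outside $\mathfrak a_i$ is within $1/8$ of 1. Finally, $|\partial_\beta^2\Phi|\le2^{2n+3}W$ for $|\beta|\le\rho_i/4$. Therefore
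$$|\Phi(0,t')|\le W^{-7},\qquad |\partial_\beta\Phi(\beta,t')-1|\le\tfrac12\qquad\text{for }|\beta|\le W^{-2},\ |t'|_\infty<\rho_i/2 .$$

So $\beta\mapsto\beta-\Phi(\beta,t')$ is a contraction of the disc $|\beta|\le W^{-2}$. Its fixed point $\beta(t')$ is holomorphic, and $\beta(0)=0$. The map
$$\psi^{i+1}(t)=\psi^i(t_{<i},\,t_i+\beta(t'),\,t')$$
satisfies properties 1, 2 and 3.

*Property 4.* The formal map $\chi=\phi^{-1}\circ\psi^{i+1}$ has components $t_k+\beta_k(t_{>k})$. We claim that $\beta_k=0$ for $k\le i$.

Suppose that $\beta_1=\dots=\beta_{k-1}=0$. By $(\mathrm G_k)$,
$$\ell_k\big(H(t_{<k},t_k+\beta,y)\big)-\ell_k(H)=\beta\,U(\beta,y),\qquad U(0,0)=1 .$$
Property 2 then gives $\beta_k\,U(\beta_k,\chi_{>k})=0$, and so $\beta_k=0$.

By property 3, the components of $\psi^{i+1}$ and $\phi$ of index greater than $i$ agree modulo $\mathfrak a_{i+1}$. They involve only $t_{>i}$. Hence $\chi$ is the identity modulo $\mathfrak a_{i+1}$, which is property 4.

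*The tail.* We now know that $|H|\le2^a$ on $\Delta_{4\theta}$. Thus $\omega(\alpha)|H_\alpha|\le2^a\theta^{-2a_n}4^{-|\alpha|}$. Summing over $\alpha\notin[0,b]^n$ gives
$$\|H-\bar H\|,\ \|\partial_j(H-\bar H)\|\le 2^a\theta^{-2a_n-1}\,n2^n2^{-b}\le\eta_n/8 .$$
Together with (4.1), this proves (4.2). ∎

### 4.3 Variation of the charts

Let $(p,\sigma)$ move along a smooth path, and denote derivatives along the path by a dot. Define the formal vector field $\xi$ by $\dot\phi=D\phi\,\xi$. Back-substitution shows that
$$\xi_j=\lambda_jt_j+\zeta_j(t_{>j}),\qquad \lambda_j=\dot r_j/r_j,\qquad \zeta_j(0)=w_j,\qquad w:=D\phi(0)^{-1}\dot p .$$
Differentiating $H=G\circ\phi$ gives
$$\dot H=\sum_k\xi_k\,\partial_kH+E,\qquad E=\Big(\big(\dot\sigma_i(f_i\circ\phi-f_i(p))\big)_i,\ 0\Big)-DH(0)w. \tag{4.3}$$

The system (4.3) is triangular with respect to the $\ell_j$. Indeed, if $k>j$ and $u$ is a series in $t_{>j}$, then $(\mathrm G_j)$ gives
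$$\ell_j(u\,\partial_kH)=u\,\partial_k\ell_j(H)=0. \tag{4.4}$$

**Proposition 4.4.** *Let $m=|w|_1+\sum_i|\dot\sigma_i|\min\{1/\sigma_i,\,2^{2d+1}\}$. Then $\sum_j\|\xi_j\|\le Km$.*

*Proof.* By (4.2), each component of $\phi$ has norm at most 4. So $\|f_i\circ\phi-f_i(p)\|$ is at most $2^{2d+1}$, and it is also at most $1/\sigma_i$. Hence $\|E\|\le m$.

Put $e_j=m+\sum_{i<j}\|\xi_i\|$ and $R_j=E+\sum_{i<j}\xi_i\partial_iH$, so that $\|R_j\|\le e_j$. We bound $\xi_j$ in terms of $e_j$.

Setting $t_{>j}=0$ in (4.3) gives
$$\dot H|_{t_{>j}=0}=\lambda_jt_j\partial_jH_j+R',\qquad \|R'\|\le2e_j .$$
By $(\mathrm N_j)$, the left side is orthogonal to $H_j$. Since $\langle H_j,t_j\partial_jH_j\rangle\ge\eta_j^2$, we obtain $|\lambda_j|\le2e_j/\eta_j$. So the left side has norm at most $4e_j/\eta_j$, and $\|\dot V_j\|_2\le Be_j/\eta_j$.

By $(\mathrm G_j)$, the series $\langle\dot V_j,H\rangle_j+\langle V_j,\dot H\rangle_j$ is constant. Divide it by $\|V_j\|_2^2$ and use (4.3) and (4.4). We get $\zeta_j\,\ell_j(\partial_jH)=c+U$, where $c$ is a constant and
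$$U=-\ell_j(R_j)-\lambda_j\ell_j(t_j\partial_jH)-\langle\dot V_j,H\rangle_j/\|V_j\|_2^2,\qquad \|U\|\le2Be_j/\eta_j^3 .$$
Evaluating at 0 gives $c=w_j-U(0)$. By (4.2), the series $\ell_j(\partial_jH)$ has an inverse of norm at most 2. So $\|\zeta_j\|\le10Be_j/\eta_j^3$.

Thus $e_{j+1}\le13Be_j/\eta_j^3\le B^{5n}e_j$, and the claim follows. ∎

### 4.4 The metric

From now on, $\phi_p$ is the adapted map at $p\in\square_3$ for the scales
$$\sigma_i(p)=\big(f_i(p)^2+\varepsilon^2\big)^{-1/2}.$$
Being triangular, $\phi_p$ is injective on $\Delta_{4\theta}$. We define a Riemannian metric $g$ on $\square_3$ by
$$|v|_g=|D\phi_p(0)^{-1}v|\qquad\text{for a tangent vector $v$ at }p .$$
Its distance is denoted by $\varrho$. Its volume density is $1/(r_1\cdots r_n)$. The product $r_1\cdots r_n$ plays the part of the local size bound in [9, 13].

**Theorem 4.5.** *There is a moderate $K_1\ge4n/\theta$ with the following properties.*

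1. *$|\ln r_j(p)|\le K_1$ for all $p\in\square_3$.*
2. *Let $p\in\square_2$, let $v\in\mathbb R^n$ with $|v|\le1/(2K_1)$, and put $p'=\phi_p(v)$. Then $k=\phi_{p'}^{-1}\circ\phi_p$ is defined on $\Delta_{\theta/4}$. It satisfies $k(v)=0$, and $\|Dk-I\|\le K_1|v|$ in operator norm.*

*Proof.* (1) Keep $p$ fixed and follow the path $s\,\sigma(p)$ for $0\le s\le1$. At $s=0$ we have $r_j=\eta_j$. Proposition 4.4 gives $|\lambda_j|\le Kq\min\{1/s,2^a\}$. Integrating, $|\ln r_j(p)|\le n\ln B+Kq(a+1)$.

(2) Follow the path $p(s)=\phi_p(sv)$, which stays in $\square_3$. Along it,
$$|\dot\sigma_i|/\sigma_i\le\sigma_i|\dot f_i|\le|DH(0)w|\le|w|_1 .$$
So the field $\xi_s$ is holomorphic on $\Delta_\theta$ and bounded there by $K(q+1)|w|_1$. Let $k_s$ be the flow of $-\xi_s$, with $k_0=\mathrm{id}$. Wherever it is defined, $\phi_{p(s)}\circ k_s=\phi_p$.

Take $K_1$ moderate and large enough. As long as $|w|\le2|v|$, the flow moves the points of $\Delta_{\theta/2}$ by at most $2K(q+1)\sqrt n\,|v|\le\theta/4$. Cauchy's estimate then gives $\|Dk_s-I\|\le K_1|v|\le1/2$ on $\Delta_{\theta/4}$.

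By injectivity, $k_s(sv)=0$. Hence $w=Dk_s(sv)v$, and so $|w|\le\frac32|v|$. By continuity, the condition $|w|\le2|v|$ therefore holds up to $s=1$. ∎

By part 2, the length of a vector $u$ at the point $v$, measured in the metric $\phi_p^*g$, is $|Dk(v)u|$. This is within a factor $1\pm K_1|v|$ of $|u|$. We will use the following consequence.

**Corollary 4.6.** *Let $h\le10^{-5}/K_1$ and $p\in\square_2$. On the real ball $|t|\le100h$, the map $\phi_p$ distorts lengths and distances by at most one percent. The image contains the $\varrho$-ball of radius $99h$ about $p$, and it has Euclidean diameter less than $1/4$.* ∎

## 5 Continuous amortization

We now bound the volume of $g$. For later use, we also treat subsets of lower dimension.

**Theorem 5.1.** *Let $k\le n+1$, and give $\square_3\times[-1,1]^k$ the product of $g$ and the Euclidean metric. A semialgebraic subset $\Gamma$ of moderate complexity and dimension at most $m\le2n+1$ has moderate $m$-dimensional volume. In particular,*
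$$\int_{\square_3}\frac{dp}{r_1(p)\cdots r_n(p)}\le(qdL)^{n^{O(1)}} .$$

*Proof.* Let $\Theta(p)$ be the vector whose coordinates are

- the $p_j$ and the $\ln r_j(p)$;
- the $u_i=\operatorname{arsinh}(f_i(p)/\varepsilon)$;
- the entries of the $\omega(\alpha)H_\alpha$ for $\alpha\in[0,b]^n$.

There are moderately many coordinates. By Theorem 4.5(1) and (4.1), each is moderate in absolute value.

*The map $\Theta$ controls the metric.* Let $p$ move and put $D=|\dot\Theta|_1$. We have $\dot u_i=\sigma_i\dot f_i$ and $|\dot\sigma_i|/\sigma_i\le|\dot u_i|$. Also $DH(0)w=(\dot u,\dot p)$. So $\|E\|\le2D$. By (4.3), the series
$$R:=\sum_j\zeta_j\partial_jH=\dot H-E-\sum_j\lambda_jt_j\partial_jH$$
satisfies $\|\bar R\|\le4D$. Applying $\ell_j$ and using (4.4),
$$\zeta_j\,\ell_j(\partial_jH)=\ell_j\Big(R-\sum_{i<j}\zeta_i\partial_iH\Big).$$
Truncating, we get $\|\bar\zeta_j\|\le2\eta_j^{-1}\big(4D+\sum_{i<j}\|\bar\zeta_i\|\big)$. As $w_j=\zeta_j(0)$, it follows that
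$$|\dot p|_g=|w|\le4(3/\eta_n)^nD\le K|\dot\Theta|_1. \tag{5.1}$$

*The fibres of $\Theta$ have moderate complexity.* Introduce a variable $z_0$ subject to $z_0\prod_i(f_i(p)^2+\varepsilon^2)=1$. Each $\sigma_i^2$ is then a polynomial of moderate degree in $(p,z_0)$.

By Proposition 4.2, fixing the value of a coordinate of $\Theta$ is a semialgebraic condition of moderate degree in the $3n+1$ variables $p,z_0,r,z$. Here an equation $\sigma_iZ=c$ is written as $\sigma_i^2Z^2=c^2$ together with $cZ\ge0$. The entries of $D\phi_p(0)$ are polynomials in the same variables. So the metric $g$ is also described by formulas of moderate complexity.

*The count.* Append the $k$ extra coordinates to $\Theta$. For a set $J$ of $m$ coordinates, let $\Theta_J$ be the corresponding map to $\mathbb R^m$. Apply (5.1), the Cauchy–Binet formula and the area formula on the $m$-dimensional strata of $\Gamma$. They bound the volume of $\Gamma$ by a moderate multiple of
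$$\sum_J\int_{\mathbb R^m}\#\big(\Gamma\cap\Theta_J^{-1}(c)\big)\,dc .$$
For almost every $c$ the fibre is discrete, by Sard's theorem. It has moderate complexity, so it has a moderate number of points. The number of sets $J$ is moderate, and so is the measure of the range of $\Theta_J$. ∎

The next lemma provides the levels used in step 2 of the algorithm.

**Lemma 5.2.** *There are $\gamma_0\in(0,1)$ with $1/\gamma_0$ moderate, and an explicit list of moderately many rational points $c\in[0,1)^q$, with the following property. For some $c$ in the list, the family $(f_i/\varepsilon-c_i)$ is $\gamma_0$-transversal on $\square_2$ for the metric $g$.*

*Proof.* Fix $\gamma\in(0,1)$ and a set $S$ of $m\le n+1$ indices. Let $\Sigma$ be the compact set of $x\in\square_2$ such that $|f_i(x)|\le2\varepsilon$ for $i\in S$, and
$$\Big|\sum_{i\in S}\mu_i\nabla(f_i/\varepsilon)\Big|_g\le\gamma\qquad\text{for some unit vector }\mu .$$
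On $\Sigma$ we have $1/(\varepsilon\sigma_i)\le\sqrt5$. So these gradients have norm at most $n$, by (4.2).

Define $\Pi(x,y)=(f_i(x)/\varepsilon)_{i\in S}+2\gamma y$ on $\Sigma\times[-1,1]^m$. The $m$ singular values of $D\Pi$ are $O(n^2)$, and the least one is at most $3\gamma$.

Let $\Gamma$ consist of the lexicographically least point of each nonempty fibre of $\Pi$. It has moderate complexity. It has dimension at most $m$, because $\Pi$ is injective on it. By Theorem 5.1 and the area formula, the image of $\Pi$ has measure at most $K'\gamma$, with $K'$ moderate and independent of $\gamma$.

Take a prime $P$ between $\max\{q,1/\gamma\}$ and twice that number. Let $c_i=(\pi(i)\bmod P)/P$, where $\pi$ is a uniformly random polynomial of degree at most $n$ over $\mathbb F_P$. Any $n+1$ of the $c_i$ are independent and uniform on the grid.

If $\gamma$-transversality fails on the set $S$, then the cube $c_S+[0,1/P)^m$ lies in the image of $\Pi$. This has probability at most $K'\gamma$. There are at most $(q+1)^{n+1}$ sets $S$. So any $\gamma_0<1/(K'(q+1)^{n+1})$ works, with a list of $P^{n+1}$ points. ∎

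## 6 Correctness and size of the triangulation

We use a standard isotopy lemma.

**Lemma 6.1.** *Let $U\subset\mathbb R^n$ be open and let $u_1,\dots,u_m$ be smooth functions on $U\times[0,1]$. Let $X$ be defined by some of the inequalities $u_i\ge0$. Assume that $X$ is compact and that, at each point of $X$, the $x$-gradients of the vanishing $u_i$ are independent. Then there is a homeomorphism between the fibres $X_0$ and $X_1$ that preserves the sign of every $u_i$.*

*Proof.* Let $s$ be the coordinate on $[0,1]$. Near a point of $X$, the other functions do not vanish, and there is a field $\partial_s+Y$ that annihilates the $u_i$ vanishing at that point. Glue these fields with a partition of unity. The result is tangent to each hypersurface $u_i=0$, and its flow gives the homeomorphism. ∎

### 6.1 Sites and affine models

Let $h\le10^{-5}/K_1$. Its value is fixed in (6.2), and the moderate constants introduced before that point do not depend on it.

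A *net* is a finite set of *sites* in $\square_2$, at mutual distance at least $h$, such that every point of $\square_{3/2}$ is within distance $2h$ of a site. Distances refer to $\varrho$. The balls of radius $h/2$ about the sites are disjoint. So Corollary 4.6 and Theorem 5.1 bound the number of sites by a moderate multiple of $h^{-n}$. In particular, a maximal $h$-separated set is a net.

A site is *inner* if it lies in $\square_{5/4}$. For an inner site $p$, let $\mathcal N(p)$ be a set of other sites that contains all those within $8h$ of $p$ and none beyond $9h$. By packing, at most $21^n$ sites lie within $9h$ of any site. Let $\mathcal W(p)=\{i:|f_i(p)|\le3\varepsilon\}$.

Given weights $\nu_p\in[0,1/2)$, define
$$\pi_p(x)=|\phi_p^{-1}(x)|^2/h^2+\nu_p$$
if $\varrho(x,p)\le20h$, and $\pi_p(x)=+\infty$ otherwise.

Fix an inner site $p$, and use the coordinate $t$ given by $x=\phi_p(ht)$ on the ball $\mathbb B=\{|t|\le4\}$. Consider the functions
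$$F_{p'}=\pi_{p'}-\pi_p\quad(p'\in\mathcal N(p)),\qquad\qquad F_i=(f_i/\varepsilon-c_i)/h\quad(i\in\mathcal W(p)).$$
Their *models* are affine functions. Writing $t_{p'}$ for the coordinate of $p'$, we put
$$M_{p'}(t)=|t_{p'}|^2-2\,t\cdot t_{p'}+\nu_{p'}-\nu_p,\qquad\qquad M_i(t)=F_i(0)+\nabla F_i(0)\cdot t .$$
We allow $t_{p'}$ and $\nabla F_i(0)$ to be replaced by approximations with error at most $h$.

There is a moderate $K_2$ such that, for each of these functions,
$$\|F-M\|_{C^1(\mathbb B)}\le K_2h,\qquad |\nabla M|\le K_2. \tag{6.1}$$
For $F_{p'}$, Theorem 4.5(2) shows that $\phi_{p'}^{-1}(x)/h=t-t_{p'}+O(K_1h)$ in the $C^1$ norm. For $F_i$, the function $(f_i\circ\phi_p-f_i(p))/\varepsilon$ is a component of $H$ multiplied by $1/(\varepsilon\sigma_i)\le\sqrt{10}$. So (4.2) and Cauchy's estimate apply.

If $i\notin\mathcal W(p)$, then (4.2) gives $|f_i|>2\varepsilon$ on $\mathbb B$. Thus $f_i-\varepsilon c_i$ has the sign of $f_i(p)$ there.

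Take $c$ as in Lemma 5.2, and assume that $K_2h\le\gamma_0/(10n)$. By Corollary 4.6 and (6.1), we have:

> (W) For every inner site $p$, the models $M_i$ with $i\in\mathcal W(p)$ are $\gamma_0/2$-transversal on $\mathbb B$.

This property and $c\in[0,1)^q$ are all that we use about $c$.

### 6.2 Choice of the weights

**Lemma 6.2.** *There is a power of two $\gamma\le\gamma_0/4$, with $1/\gamma$ moderate and independent of $h$, for which the following holds. If (W) holds, there are weights in $\gamma\mathbb Z\cap[0,1/2)$ such that, at every inner site, the family of all models is $\gamma$-transversal on $\mathbb B$.*

*Proof.* Choose the weights independently and uniformly. Consider an inner site $p$ and sets $T\subset\mathcal N(p)$ and $S\subset\mathcal W(p)$ with $|T|+|S|\le n+1$. The associated *bad event* is that the condition of Definition 2.2 fails for the set $T\cup S$. By (W), we may assume that $T\ne\emptyset$.

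The gradients of the models do not depend on the weights. If the event is possible, fix a unit vector $\mu=(\mu_T,\mu_S)$ with $|\sum\mu_k\nabla M_k|\le\gamma$. When the event occurs, all these models are at most $\gamma$ in absolute value at some point of $\mathbb B$. So (W) gives
$$\tfrac12\gamma_0|\mu_S|\le\gamma+\sqrt{n+1}\,K_2|\mu_T| .$$
Hence $1/|\mu_{p'}|$ is moderate for some $p'\in T$.

The event also forces $|\sum\mu_kM_k(0)|\le(n+5)\gamma$. The weight $\nu_{p'}$ occurs in this sum with coefficient $\mu_{p'}$. So the event has probability at most $K_3\gamma$, with $K_3$ moderate.

Each event depends on at most $n+2$ weights. Each weight affects at most $D_0=21^n(21^n+q+1)^{n+1}$ events. Choose $\gamma$ with $(2D_0)^{n+2}K_3\gamma<1$.

Now fix the weights one at a time. By Markov's inequality and a union bound, some value of the next weight multiplies no conditional probability by more than $2D_0$. At the end, every bad event has conditional probability less than 1, so none occurs. ∎

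We now fix $h$, a power of two with $1/h$ moderate, such that
$$h\le10^{-5}/K_1,\qquad K_2h\le\gamma/(10n). \tag{6.2}$$

### 6.3 The cell complex

*Proof of Theorem 3.1.* Take $L=\lfloor\log\kappa(f)\rfloor+1$, and let
$$Q=\{x: f_i(x)\ge\varepsilon c_i\text{ for }i\le2n\}\subset\square_1 .$$
For $x\in Q$, let $T(x)$ be the set of sites that minimize $\pi_p(x)$. Let $\mathbf s(x)$ be the vector of signs of the $f_i(x)-\varepsilon c_i$. A *cell* is a nonempty level set of the pair $(T,\mathbf s)$.

Every $x\in\square_{3/2}$ has a site $p'$ with $\pi_{p'}(x)<4.6$. So all minimizers are within $2.2h$ of $x$, and they are inner if $x\in Q$. Therefore, in the coordinate of an inner site $p$, the set where $p$ is a minimizer is
$$C_p=\{t\in\mathbb B: F_{p'}\ge0\text{ for all }p'\in\mathcal N(p)\}.$$
On $C_p$, the signs of the $F_{p'}$ and $F_i$ determine $(T,\mathbf s)$, and conversely.

At each point with $3\le|t|\le4$, some $F_{p'}$ is less than $-4$. So the interpolant $(1-s)M_{p'}+sF_{p'}$ is negative there for all $s\in[0,1]$. Also, every $M_{p'}(0)$ is positive. By convexity,
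$$\mathcal P_p=\{t\in\mathbb R^n: M_{p'}\ge0\text{ for all }p'\in\mathcal N(p)\}$$
is a polytope contained in $|t|<3$.

By Lemma 6.2, (6.1) and (6.2), the interpolants of all the models satisfy the independence hypothesis of Lemma 6.1. We obtain a homeomorphism $\mathcal P_p\to C_p$ that takes the signs of the models to the signs of the functions $F$.

The sign classes of the models in $\mathcal P_p$ are relatively open convex polytopes. The boundary of each is the union of the classes obtained by turning some signs into zeros. Hence the cells form a regular CW decomposition of $Q$. Moreover, $(T',\mathbf s')$ is a face of $(T,\mathbf s)$ exactly when $T'\supset T$ and $\mathbf s'_i\in\{0,\mathbf s_i\}$ for all $i$.

A regular CW complex is triangulated by the complex $\mathcal K$ of chains in its face poset, and each open simplex lies in the largest cell of its chain [5]. We attach to the simplex the sign vector of that cell.

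Each inner site carries at most $(21^n+q)^{O(n)}$ cells. Each chain has at most $n+1$ cells, all carried by one site. Since the number of sites is moderate, so is the size of $\mathcal K$.

Finally, apply Lemma 6.1 to the functions $f_i-s\varepsilon c_i$, with $X$ defined by the first $2n$ of them. All fibres of $X$ lie in $\square_1$, where $f$ is $\varepsilon$-transversal. So the hypothesis holds, and we get a homeomorphism $Q\to\square_1$ that takes $\mathbf s$ to the sign vector of $f$. ∎

## 7 Error and complexity analysis of the effective version

### 7.1 The condition number of an integer system

**Lemma 7.1.** *A regular system with integer coefficients of bit-size at most $\tau$ satisfies $\log\kappa(f)\le\tau d^{O(n)}$.*

*Proof.* We use [16, Theorem 1]. Consider $e$ integer equations and non-strict inequalities in $m\ge2$ variables, and an integer polynomial to be minimized. Suppose all degrees are at most an even number $D$, and all coefficients are at most $A\ge2m+2e$ in absolute value. Then a nonzero minimum on a compact component has absolute value at least $(2^{4-m/2}AD^m)^{-m2^mD^m}$.

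For $|S|\le n+1$, apply this to
$$\sum_{i\in S}f_i^2+\Big|\sum_{i\in S}\mu_i\nabla f_i\Big|^2\qquad\text{on }\square_1\times\{|\mu|=1\}.$$
The function is positive by regularity, so it is at least $2^{-\tau d^{O(n)}}$. Normalizing the $f_i$ divides them by factors of at most $N2^\tau$. ∎

From now on, $L$ is this a priori bound, taken to be at least $\tau$. Moderate then means at most $(qd\tau)^{n^{O(1)}}$. The constants $K_1,K_2,K_3,1/\gamma_0,1/\gamma,1/h$ are chosen, in the order in which they were introduced, as powers of two of this form with sufficiently large absolute exponents.

### 7.2 Finite-precision computations

**Lemma 7.2.** *Let $p\in\square_2$ be rational of moderate bit-size. In moderate time we can evaluate, to any moderate number of digits, the map $\phi_p$ on $\Delta_\theta$, the matrix $DH(0)$, and $\phi_p^{-1}$ on the $\varrho$-ball of radius $30h$. For a rational point $x$, we can either approximate $\phi_p^{-1}(x)$ in this way or certify that $\varrho(x,p)>20h$.*

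*Proof.* Run the construction of Proposition 4.2 to a moderate order $T$, solving for each $\beta$ order by order. It uses moderately many ring operations, $n$ divisions to get the $z_j$, and $n$ root computations to get the $r_j$.

Every intermediate value is a polynomial in $p,\sigma_i^2,r_j,z_j$ of moderate degree. The logarithm of the sum of the absolute values of its coefficients is moderate too, by the same induction over the $n$ stages as for the degree. Also $\sigma_i^2\le4^L$, $z_j\le\eta_j^{-2}$ and $e^{-K_1}\le r_j\le1$. So all intermediate values are at most $2^{K'}$ in absolute value, for a moderate $K'$.

The divisors are at least $\eta_j^2$. The polynomial $\|H_j\|_2^2$ has derivative at least $2\eta_j^2/r_j$ at $r_j$, and this root is found by bisection. Each step therefore loses a moderate number of digits. A moderate working precision suffices for the whole computation.

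By Proposition 4.3, truncating $\phi_p$ at order $T$ causes an error of at most $2^{n-T}$ on $\Delta_\theta$. The inverse is computed by back-substitution,
$$t_j=\big(x_j-p_j-A_j(t_{>j})\big)/r_j\qquad(j=n,\dots,1),$$
which again loses a moderate number of digits. If a computed $|t_j|$ exceeds $50h$, we stop. Corollary 4.6 then shows that $\varrho(x,p)>20h$. ∎

### 7.3 Bit cost

*Proof of Theorem 3.2.* We go through the four steps of the algorithm.

*Step 1.* Start with the site 0. For each site $p$, form the candidates $\phi_p(v)$, for $v\in\frac h{10n}\mathbb Z^n$ with $|v|\le3h$. Round them to a fixed dyadic grid that is fine enough to move them by at most $h/100$ in the distance $\varrho$. By Theorem 4.5(1), a moderate number of digits is enough.

Treat the candidates in $\square_2$ one at a time. Accept a candidate $x$ as a new site if $|\phi_{p'}^{-1}(x)|$, computed with error at most $h/100$, exceeds $1.2h$ for every existing site $p'$. A point certified to be farther than $20h$ from $p'$ passes the test for $p'$.

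The sites are $h$-separated, so the process stops after moderately many steps. Each treated candidate ends within $1.3h$ of a site.

Let $x\in\square_{3/2}$ be within $2h$ of a site. Then $x$ is within $h/5$ of a treated candidate, hence within $1.5h$ of a site. So the points within $2h$ of a site form a nonempty, open and closed subset of $\square_{3/2}$. The sites therefore form a net. Lemma 7.2 gives the sets $\mathcal N(p)$ and models with rational coefficients.

*Step 2.* Go through the list of Lemma 5.2 until (W) holds. Some point of the list passes. Testing (W) means deciding moderately many existential sentences with at most $2n+1$ variables and rational coefficients of moderate bit-size.

*Step 3.* Fix the weights as in the proof of Lemma 6.2. A conditional probability is computed exactly by enumerating at most $\gamma^{-(n+2)}$ assignments. Each assignment requires deciding one sentence of the same kind.

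*Step 4.* List the nonempty sign classes of the models in each $\mathcal P_p$ by linear programming, adding one affine function at a time. Keep the classes with $\mathbf s_i\ge0$ for $i\le2n$, identify those with the same label $(T,\mathbf s)$, and list the chains.

Each step takes moderate time. By §6.3, the output is a triangulation of $f$. ∎

*Proof of Corollary 3.3.* The regular systems form an open subset $\mathcal R$ of a coefficient space of dimension at most $qN$. By Lemma 6.1, systems in the same connected component of $\mathcal R$ have the same triangulations. So it suffices to find a system of small bit-size in each component.

The set $\mathcal R$ is defined by a conjunction of universal formulas with $O(n)$ quantified variables. By quantifier elimination [2, Theorem 1.3.1], membership in $\mathcal R$ is determined by the signs of nonzero integer polynomials of degree $d^{O(n)}$ and bit-size $d^{O(nqN)}$. Each component of $\mathcal R$ contains a component of the set where none of these polynomials vanishes.

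By [2, Theorem 4.1.2], every component of a set defined by strict inequalities of degree $D$ and bit-size $\tau'$ in $m$ variables contains a rational point of bit-size $\tau'D^{O(m)}$. Clearing denominators, we obtain in each component of $\mathcal R$ an integer system with $\tau=d^{O(nqN)}$. Theorem 3.2 now gives the bound. ∎
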